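# The vector Riesz transform has a larger norm than the Hilbert transform

Claude

*Autonomous unpublished manuscript*

**Abstract.** Each Riesz transform on $\mathbb R^n$ has the same $L^p$ norm as the Hilbert transform, namely $\cot(\pi/2p^*)$. This number is the natural candidate for the sharp constant in Stein's inequality for the full vector of Riesz transforms. It is correct for $p=2$, and asymptotically correct as $p\to\infty$. We prove that the sharp constant is strictly larger for every $p\ne2$ and every $n\ge2$. The one-dimensional constants also fail in the reverse inequality, in the Essén–Verbitsky inequality and in Davis's weak type inequality. The main step is a second order expansion of an anisotropically rescaled Riesz transform.

## 1. Introduction

Let $R=(R_1,\dots,R_n)$ be the Fourier multiplier with symbol $-i\xi/|\xi|$. For $n=1$ it is the Hilbert transform $H$. For $1<p<\infty$ put $p^*=\max\{p,p/(p-1)\}$ and $c_p=\cot(\pi/2p^*)$. With suprema over real nonzero $f$ on $\mathbb R^n$, and Euclidean norms on vectors, define

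$$A_p(n)=\sup\frac{\|Rf\|_p}{\|f\|_p},\qquad A_p'(n)=\sup\frac{\|f\|_p}{\|Rf\|_p},\qquad A_p''(n)=\sup\frac{\|(f,Rf)\|_p}{\|f\|_p}.$$

Let $K(n)$ be the best constant in $\lambda|\{|Rf|>\lambda\}|\le K(n)\|f\|_1$ for real $f$.

### Previous results

In dimension one these constants are known.

- Pichorides [13] and Cole proved $A_p(1)=A_p'(1)=c_p$.
- Verbitsky [15] and Essén [10] proved $A_p''(1)=(1+c_p^2)^{1/2}$.
- Davis [7] proved $K(1)=K_D:=\pi^2/(8\mathsf C)\approx1.347$, where $\mathsf C$ is Catalan's constant.

Stein [14] proved that $A_p(n)$ is bounded independently of $n$. Iwaniec and Martin [11] proved that each component has norm $\|R_j\|_p=c_p$; see also Bañuelos and Wang [3]. These papers also give $A_p(n)\le\sqrt2\,c_p$ for $p\ge2$, and $A_p(n)\le2(p^*-1)$ for all $p$, respectively. Bañuelos [2] shows that $A_p(n)/c_p\to1$ as $p\to\infty$.

The paper [2] singles out two problems that had been open for over forty years, even for special exponents such as powers of $2$. They are the norm of the Beurling–Ahlfors transform and the sharp constant in Stein's inequality. The first has since been solved [1], and there the classical lower bound is the true value. For the second, the best lower bound I know of is the classical one, $A_p(n)\ge c_p$.

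At $p=1$, Ouyang, Spector and Stockdale [12] proved $K(n)\le2$. The paper [16] on sharp weak type bounds treats single components and leaves the vector constant open.

### New results

**Theorem 1.** Let $1<p<\infty$, $p\neq2$. There is $\eta_p>0$ such that for all $n\ge2$,

$$A_p(n)\ge c_p+\eta_p,\qquad A_p'(n)\ge c_p+\eta_p,\qquad A''_p(n)\ge(1+c_p^2)^{1/2}+\eta_p .$$

Thus $A_p(n)=c_p$ if and only if $n=1$ or $p=2$. By restricting to real functions, we see that the complex Riesz transform $R_1+iR_2$ and the Clifford Hilbert transform $\sum_{j\le n} e_jR_j$, $n\ge 2$, also have norm greater than $c_p$ for $p\ne2$.

**Theorem 2.** For $1<p<2$ and $n\ge2$,

$$A_p(n)^p\ge\frac{2^{1-p/2}}{(p-1)\Gamma(p/2)}.$$

In particular, $\liminf_{p\to1}A_p(n)/c_p\ge\sqrt{\pi/2}$. So the asymptotic equality at $p=\infty$ has no counterpart at $p=1$.

**Theorem 3.** For every $n\ge2$ we have $K(n)>K_D$.

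These theorems decide whether the one-dimensional constants persist in higher dimensions. They do not determine the exact values, and I give no numerical estimate of $\eta_p$ for $p>2$.

### Method

Colombo and Gantner [6] treat the gradient as one quaternionic operator $\nabla=\sum e_j\partial_j$, with $\nabla^2=-\Delta$. They obtain its powers on the positive spectral subspace by integrating the $S$-resolvent along the imaginary axis, and then separate the scalar and vector parts. At exponent zero the corresponding operator is the spectral projection

$$\tfrac12(I+\operatorname{sgn}\nabla)=\tfrac12\Big(I-\sum e_jR_j\Big).$$

Their construction applies equally to modified Fourier laws $\sum e_ja_j\partial_j$. The rescaled Riesz transform that we expand can be written as $-\operatorname{sgn}T_\varepsilon$ for an operator of this form,

$$T_\varepsilon=e_1\partial_x+\varepsilon e_2\partial_y .$$

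This family joins the Hilbert transform ($\varepsilon=0$) to the vector Riesz transform ($\varepsilon=1$).

If $c_p$ were the sharp constant, an extremal envelope would have to equal Pichorides' harmonic function in a sector (§3). The $\varepsilon^2$ term of $\operatorname{sgn}T_\varepsilon$ would then force a certain quadratic form to be nonpositive (§4). This form almost vanishes on the perturbation that corresponds to rotating the plane. A correction of that perturbation makes it positive (§5).

The envelope follows Burkholder's method [5] and the relaxation method of the calculus of variations. We also use analytic martingales, as in Edgar [9], and a lacunary substitution, as in Bourgain [4]. The proofs rely only on standard facts about superharmonic functions, martingales and Brownian motion.

## 2. The torus and the envelope

All integrals over $\mathbb T^k=(\mathbb R/2\pi\mathbb Z)^k$ are normalized. Let $\mathcal P$ be the space of real trigonometric polynomials on $\mathbb T^2$ with mean zero. On $\mathcal P$, define $R$ by the multiplier $m(k)=-ik/|k|$, and write

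$$\mathcal Df=(f,Rf):\mathbb T^2\to\mathbb R\times\mathbb R^2.$$

**Lemma 4.** For $n\ge2$, the inequalities defining $A_p(n)$, $A_p'(n)$, $A_p''(n)$ and $K(n)$ hold on $\mathcal P$ with the same constants.

*Proof.* Let $f\in\mathcal P$, and let $\chi\ne0$ be real with $\hat\chi\in C_c^\infty(\mathbb R^n)$. Put $g_L(x)=\chi(x/L)f(x_1,x_2)$. For each frequency $k\ne0$,

$$(m(k+\xi/L)-m(k))\hat\chi(\xi)\to0\quad\text{in }C_c^\infty\text{ as }L\to\infty .$$

Hence $Rg_L-\chi(\cdot/L)(Rf,0)$ is $o(1)$ in $L^\infty$ and $o(L^{n/p})$ in $L^p$. For continuous periodic $h$ and $p\ge1$ we also have

$$L^{-n}\int|\chi(x/L)|^ph(x)\,dx\to\|\chi\|_p^p\int_{\mathbb T^2}h.$$

This proves the three $L^p$ assertions.

For the weak type assertion, choose $\chi\ge1-\eta$ on $[0,1]^n$ with $\|\chi\|_1\le1+\eta$. Apply the weak type inequality to $g_L$ at level $1-2\eta$ and let $L\to\infty$. This gives

$$(1-2\eta)|\{|Rf|>1\}|\le K(n)(1+\eta)\|f\|_1.$$

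Now let $\eta\to0$. ∎

We will prove the following general statement.

**Theorem 5.** Let $1<p<\infty$, $p\ne2$. Let $v:[0,\infty)^2\to\mathbb R$ be continuous and homogeneous of degree $p$, with $v(1,c_p)\ge0$ and $v(0,1)>0$. Let $V(a,\mathbf b)$ be either $v(|a|,|\mathbf b|)$ or $v(|\mathbf b|,|a|)$. Then $\int_{\mathbb T^2}V(\mathcal Df)>0$ for some $f\in\mathcal P$.

Theorem 1 follows from Lemma 4 and Theorem 5, applied to

$$v(s,t)=t^p-c_p^ps^p\qquad\text{and}\qquad v(s,t)=(s^2+t^2)^{p/2}-(1+c_p^2)^{p/2}s^p.$$

The gap is independent of $n$ because the polynomials are.

For a function $V$ on $\mathbb R\times\mathbb R^2$, define its *envelope*

$$U(P)=\sup_{f\in\mathcal P}\int_{\mathbb T^2}V(P+\mathcal Df)\in(-\infty,\infty].$$

**Lemma 6.** Let $V$ be a continuous function of $(|a|,|\mathbf b|)$, or an increasing limit of such functions. Then $U\ge V$, and $U$ is lower semicontinuous and depends only on $(|a|,|\mathbf b|)$. Moreover,

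$$\int_{\mathbb T^2}U(P+\mathcal Df)\le U(P)\qquad(P\in\mathbb R^3,\ f\in\mathcal P).\tag{1}$$

*Proof.* By monotone convergence we may assume that $V$ is continuous. Taking $f=0$ gives $U\ge V$. As a supremum of continuous functions, $U$ is lower semicontinuous.

Let $B$ be an integer matrix that is a positive multiple of a rotation $\rho$. The map $x\mapsto B^Tx$ preserves the measure on $\mathbb T^2$, and

$$R(f\circ B^T)=\rho\,(Rf)\circ B^T.$$

So $U(a,\rho\mathbf b)\ge U(a,\mathbf b)$. These rotations form a dense subgroup of $SO(2)$. Hence $U$ is invariant under this subgroup and, by lower semicontinuity, under all of $SO(2)$. Since also $U(-P)=U(P)$, the function $U$ depends only on $(|a|,|\mathbf b|)$.

To prove (1), list the elements of $\mathcal P$ with rational coefficients as $f_1,f_2,\dots$. Put $U_j(P)=\int V(P+\mathcal Df_j)$, so that $U=\sup_jU_j$. Given real trigonometric polynomials $\chi_1,\dots,\chi_J$, set

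$$g_N(x)=f(x)+\sum_{j\le J}\chi_j(x)f_j(Nx).$$

For large integers $N$ we have $g_N\in\mathcal P$. Since $m(Nk+l)\to m(k)$ for $k\neq0$,

$$\mathcal Dg_N(x)=\mathcal Df(x)+\sum_j\chi_j(x)(\mathcal Df_j)(Nx)+o(1)$$

uniformly. For continuous $h$ we have $\int h(x,Nx)\,dx\to\iint h$, as one checks on characters. Therefore

$$U(P)\ge\iint V\Big(P+\mathcal Df(x)+\sum_j\chi_j(x)\mathcal Df_j(x')\Big)\,dx\,dx'.$$

By Fejér approximation and bounded convergence, this also holds when the $\chi_j$ are the indicators of a measurable partition. Partition according to the first index $j\le J$ that maximizes $U_j(P+\mathcal Df(x))$. We obtain

$$U(P)\ge\int\max_{j\le J}U_j(P+\mathcal Df).$$

Let $J\to\infty$. ∎

Put $U_0(a+ib)=U(a,(b,0))$. Taking $f=r\cos x_1$ in (1) gives the super-mean inequality for $U_0$ on every circle. Consequently, if $U(0)=0$, then $U_0$ is superharmonic on $\mathbb C$.

**In §§3–5 we assume that Theorem 5 fails for $V$, and derive a contradiction.** Thus $U(0)=0$, and $U$ is homogeneous of degree $p$.

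## 3. The envelope is determined in a sector

Let $\alpha=\pi/(2p)$. Choose $\omega\in\{1,i\}$ as follows.

- If $V=v(|a|,|\mathbf b|)$, take $\omega=i$ for $p>2$ and $\omega=1$ for $p<2$.
- If $V=v(|\mathbf b|,|a|)$, take $\omega=1$ for $p>2$ and $\omega=i$ for $p<2$.

The sector

$$\Sigma=\{\omega re^{i\theta}:r>0,\ |\theta|<\alpha\}$$

is convex, because $p>1$.

**Lemma 7.** There is a real $c\ne0$ such that $U_0(z)=c\operatorname{Re}\,(z/\omega)^p$ on $\Sigma$.

*Proof.* Write $U_0(\omega re^{i\theta})=r^pu(\theta)$, where $u$ is even. Since $U_0$ is superharmonic, $u$ is integrable and $\mu=-(u''+p^2u)$ is a nonnegative measure. So $u$ agrees almost everywhere with a continuous function. It agrees with that function everywhere, because a superharmonic function is the limit of its averages over shrinking discs.

The inequality $U\ge V$ and the choice of $\omega$ give

$$\begin{aligned}
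p>2:&\quad u(\pm\alpha)\ge v(\sin\alpha,\cos\alpha)\ge0,&& u(0)\ge v(0,1)>0;\\
p<2:&\quad u(\pm\alpha)\ge v(\cos\alpha,\sin\alpha)\ge0,&& u(\pi/2)\ge v(0,1)>0.
\end{aligned}$$

Integrating by parts twice,

$$0\le\int_{(-\alpha,\alpha)}\cos p\theta\,d\mu(\theta)=-p\,\big(u(\alpha)+u(-\alpha)\big)\le0.$$

Hence $\mu$ vanishes on $(-\alpha,\alpha)$, and $u=c\cos p\theta$ there.

If $p>2$, then $c=u(0)>0$. If $p<2$ and $c=0$, variation of constants gives

$$u(\pi/2)=-\frac1p\int_{(0,\pi/2)}\sin\big(p(\tfrac\pi2-s)\big)\,d\mu(s)\le0,$$

which is a contradiction. ∎

On $\Sigma$, with $z=a+ib$, define

$$\Psi(z)=c\,(z/\omega)^p,\qquad G=\operatorname{Re}\Psi,\qquad W=G_b/b .$$

Subscripts $a,b$ denote partial derivatives. Thus

$$G_b=-\operatorname{Im}\Psi',\qquad G_{ab}=-\operatorname{Im}\Psi'',\qquad G_{bb}=-\operatorname{Re}\Psi''.$$

If $\omega=i$, then $b\ge|z|\cos\alpha$ on $\Sigma$. If $\omega=1$, then $G$ is real analytic and even in $b$, so $W$ extends smoothly across $b=0$. In both cases, by homogeneity,

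$$|W|+|G_{ab}|+|G_{bb}|\le C|z|^{p-2}\quad\text{on }\Sigma.\tag{2}$$

From now on, $C$ and $\gamma$ denote positive constants that depend only on $p$ and $c$ and may change from line to line.

On the open set $\{(a,\mathbf b):a+i|\mathbf b|\in\Sigma\}$ we have $U(a,\mathbf b)=G(a+i|\mathbf b|)$. By the same two cases, this function is smooth. Locally uniformly in $z=a+ib\in\Sigma$,

$$U\big(a,(b+\eta_1,\eta_2)\big)=G(z)+G_b(z)\eta_1+\tfrac12W(z)\eta_2^2+O\big(\eta_1^2+|\eta_1\eta_2|+|\eta_2|^3\big).\tag{3}$$

## 4. A necessary condition from the anisotropic nabla operator

Write $(x,y)$ for the coordinates of $\mathbb T^2$. Let $\Lambda=|\partial_x|$, and let $H=-\partial_x\Lambda^{-1}$ be the Hilbert transform in $x$. Identify $\mathbb R^2$ with the span of the quaternion units $e_1,e_2$.

We work with trigonometric polynomials that have no frequency of the form $(0,l)$. On these, the following formulas are elementary identities for finitely many Fourier modes. Since $T_\varepsilon^2=\Lambda^2-\varepsilon^2\partial_y^2$, the pseudo-resolvent of [6] on the imaginary axis is

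$$(T_\varepsilon^2+t^2)^{-1}=(\Lambda^2+t^2)^{-1}+\varepsilon^2\partial_y^2(\Lambda^2+t^2)^{-2}+O\big(\varepsilon^4(1+t^2)^{-3}\big).$$

Insert this in

$$\operatorname{sgn}T_\varepsilon=\frac2\pi\int_0^\infty T_\varepsilon(T_\varepsilon^2+t^2)^{-1}\,dt.$$

We get

$$-\operatorname{sgn}T_\varepsilon=e_1H\Big(1+\frac{\varepsilon^2}2\Lambda^{-2}\partial_y^2\Big)-\varepsilon e_2\Lambda^{-1}\partial_y+O(\varepsilon^3).\tag{4}$$

For $\varepsilon=1/N$, comparison of symbols shows that the vector Riesz transform of $f(Nx,y)$ is $(-\operatorname{sgn}T_\varepsilon\, f)(Nx,y)$. The map $(x,y)\mapsto(Nx,y)$ preserves measure. So **(1) remains true with $R$ replaced by $-\operatorname{sgn}T_{1/N}$.**

An *analytic polynomial* is a trigonometric polynomial on $\mathbb T$ with nonnegative frequencies.

**Lemma 8.** Let $F,\Phi$ be analytic polynomials with $F(\mathbb T)\subset\Sigma$ and $\int\Phi=0$. Then

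$$\int_{\mathbb T}W(F)(\operatorname{Re}\Phi)^2+\frac12\operatorname{Re}\int_{\mathbb T}\Psi''(F)\,\Lambda\Phi\;\overline{\Lambda^{-1}\Phi}\le0.\tag{5}$$

*Proof.* Put $z_0=\int F$ and $\phi=\operatorname{Re}\Phi$. For small real $\delta$, the function

$$F^\delta(x,y)=F(x)+\delta\,\Lambda\Phi(x)\cos y$$

takes values in a compact subset of $\Sigma$. By convexity, so does its analytic extension in the first variable to the closed disc. The mean value property therefore gives

$$\int G(F^\delta(x,y))\,dx=G(z_0)\quad\text{for every }y.\tag{6}$$

Let $f=\operatorname{Re}(F^\delta-z_0)$, so that $Hf=\operatorname{Im}(F^\delta-z_0)$. By (4), the two components of $-\operatorname{sgn}T_\varepsilon\, f$ are

$$Hf-\frac{\varepsilon^2\delta}2\operatorname{Im}(\Lambda^{-1}\Phi)\cos y+O(\varepsilon^3),\qquad \varepsilon\delta\,\phi\sin y+O(\varepsilon^3).$$

Apply (1) at $P=(\operatorname{Re}z_0,(\operatorname{Im}z_0,0))$, where $U(P)=G(z_0)$, and expand by (3). The terms of order zero cancel by (6). Divide by $\varepsilon^2/2$ and let $\varepsilon=1/N\to0$ with $\delta$ fixed. This gives

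$$\iint\Big[\delta^2\,W(F^\delta)\phi^2\sin^2y-\delta\,G_b(F^\delta)\operatorname{Im}(\Lambda^{-1}\Phi)\cos y\Big]\le0 .$$

Now

$$G_b(F^\delta)=G_b(F)-\delta\operatorname{Im}\big(\Psi''(F)\Lambda\Phi\big)\cos y+O(\delta^2).$$

The term of order $\delta$ in the integral vanishes because $\int\cos y=0$. Dividing by $\delta^2/2$ and letting $\delta\to0$, we obtain

$$\int W(F)\phi^2+\int\operatorname{Im}\big(\Psi''(F)\Lambda\Phi\big)\operatorname{Im}(\Lambda^{-1}\Phi)\le0.$$

Both $g_1=\Psi''(F)\Lambda\Phi$ and $g_2=\Lambda^{-1}\Phi$ have only positive frequencies. Hence $\int\operatorname{Im}g_1\operatorname{Im}g_2=\frac12\operatorname{Re}\int g_1\overline{g_2}$, and (5) follows. ∎

Let $\zeta_1,\zeta_2,\dots$ be independent and uniformly distributed on the unit circle.

**Lemma 9.** For $1\le k\le J$, let $d_k,q_k$ be continuous complex functions of $(\zeta_1,\dots,\zeta_{k-1})$. Let $F_0$ be constant, and put

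$$F_k=F_{k-1}+d_k\zeta_k,\qquad X=\operatorname{Re}\sum_{k\le J}q_k\zeta_k.$$

If all values of $F_J$ lie in $\Sigma$, then

$$Q:=\mathbb E\big[W(F_J)X^2\big]-\frac12\sum_{k\le J}\mathbb E\big[G_{bb}(F_{k-1})|q_k|^2\big]\le0.\tag{7}$$

*Proof.* By convexity and backward induction, all the closed discs $\{F_{k-1}+d_k\zeta:|\zeta|\le1\}$ lie in one compact subset of $\Sigma$. In particular $h(F_k)$ is a martingale for every harmonic $h$ on $\Sigma$. By uniform approximation we may assume that $d_k$ and $q_k$ are trigonometric polynomials.

Substitute $\zeta_k=e^{iM^kx}$, where $M$ is a large integer. Let $F$ and $\Phi_k$ be the functions of $x$ obtained from $F_J$ and $q_k\zeta_k$. The frequencies arising from $d_k\zeta_k$ and $q_k\zeta_k$ are $M^k(1+O(1/M))$, and their number is bounded independently of $M$. Thus $F$ and $\Phi=\sum\Phi_k$ satisfy the hypotheses of Lemma 8, and

$$\Lambda^{\pm1}\Phi_k=M^{\pm k}\big(\Phi_k+O(1/M)\big)$$

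uniformly. Consider

$$I_{jk}=\int\Psi''(F)\,\Lambda\Phi_j\,\overline{\Lambda^{-1}\Phi_k}.$$

- If $j>k$, then $I_{jk}=0$ exactly. Indeed, $\Psi''(F)$ has nonnegative frequencies, and every frequency of $\Phi_j$ exceeds every frequency of $\Phi_k$.
- If $j<k$, then $I_{jk}=O(M^{j-k})$.
- If $j=k$, then $I_{kk}=\int\Psi''(F)|\Phi_k|^2+O(1/M)$.

As $M\to\infty$, the law of $(e^{iMx},\dots,e^{iM^Jx})$ converges weakly to that of $(\zeta_1,\dots,\zeta_J)$, as one checks on characters. So (5) becomes

$$\mathbb E\big[W(F_J)X^2\big]+\frac12\sum_k\mathbb E\big[\operatorname{Re}\Psi''(F_J)\,|q_k|^2\big]\le0.$$

Since $\operatorname{Re}\Psi''=-G_{bb}$ is harmonic, we may replace $F_J$ by $F_{k-1}$ in the $k$-th summand. ∎

For the inequality $\|Rf\|_p\le c_p\|f\|_p$ with $p>2$, one has $W\le G_{bb}$ throughout $\Sigma$. So (7) holds when $F_k$ is constant. To violate it we must correlate $X$ with $F$.

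## 5. A martingale that violates the condition

On $\Sigma$ define

$$d(z)=\tfrac12\operatorname{dist}(z,\partial\Sigma),\qquad\sigma(z)=|z|^{2-p}G_{ab}(z).$$

Set $F_0=\omega$ and, recursively,

$$d_k=d(F_{k-1}),\qquad\sigma_k=\sigma(F_{k-1}),\qquad F_k=F_{k-1}+d_k\zeta_k.$$

This martingale stays in $\Sigma$. Put

$$b_k=\operatorname{Im}F_k,\qquad Y_J=\sum_{k\le J}\sigma_kd_k\operatorname{Re}\zeta_k,\qquad S_J=\sum_{k\le J}\mathbb E\big[|F_{k-1}|^{p-2}\sigma_k^2d_k^2\big].$$

In the next two proofs, for $z\in\Sigma$ we write $r=|z|$, $d=d(z)$ and $z'=z+d\zeta$, with $\zeta$ uniform on the circle. Since $d\le r/2$, every point of the disc with centre $z$ and radius $d$ has modulus between $r/2$ and $3r/2$. We will use the standard fact that $\mathbb Eh(z')-h(z)$ is $d^2/4$ times a weighted average of $\Delta h$ over this disc.

**Lemma 10.** $S_J\to\infty$ as $J\to\infty$.

*Proof.* Let $S_J^*=\sum_{k\le J}\mathbb E[|F_{k-1}|^{p-2}d_k^2]$. Since $\Delta|z|^p=p^2|z|^{p-2}$,

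$$\mathbb E|F_J|^p\le1+CS_J^*.$$

Suppose that $S_J^*$ is bounded. Then $F_J$ converges almost surely and in $L^p$. Its limit lies in $\partial\Sigma$, because $d(F_{k-1})=|F_k-F_{k-1}|\to0$. The function $G$ is continuous on $\overline\Sigma$, vanishes on $\partial\Sigma$, and satisfies $|G|\le|c||z|^p$. Hence $\mathbb EG(F_J)\to0$. But $\mathbb EG(F_J)=G(\omega)=c\ne0$. Therefore $S_J^*\to\infty$.

It remains to compare the two sums. At $z=\omega re^{i\theta}$,

$$|\sigma(z)|=|c|\,p(p-1)\,|\sin((p-2)\theta)|.$$

Because $p\ne2$, we have $0<|p-2|\alpha<\pi/2$. So $|\sigma(z)|\ge\gamma|\ell(z)|/r$, where $\ell(z)=\operatorname{Im}(z/\omega)$.

The functions $\ell$ and $d$ are homogeneous of degree one and have no common zero in $\overline\Sigma\setminus\{0\}$. Thus

$$\mathbb E\,\ell(z')^2=\ell(z)^2+d^2/2\ge\gamma r^2.$$

Also $d(z')\ge d/2$. It follows that

$$\mathbb E\big[|z'|^{p-2}\sigma(z')^2d(z')^2\big]\ge\gamma r^{p-2}d^2.$$

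Taking $z=F_{k-1}$ and summing gives $S_{J+1}\ge\gamma S_J^*$. ∎

**Lemma 11.** For all $J$ and all real $t$,

$$\mathbb E\big[|F_J|^{p-2}(tY_J-b_0)^2\big]\le C(1+t^2S_J).$$

*Proof.* Since $p>1$, we can fix $\kappa$ with $|p-2|<\kappa<p$. Put

$$w(\omega re^{i\theta})=r^{p-2}\cos\kappa\theta.$$

As $\kappa\alpha<\pi/2$, on $\Sigma$ we have

$$\gamma r^{p-2}\le w\le r^{p-2},\qquad|\nabla w|\le Cr^{p-3},\qquad\Delta w=\big((p-2)^2-\kappa^2\big)r^{-2}w\le-\gamma r^{p-4}.$$

Consequently

$$\mathbb Ew(z')\le w(z)-\gamma r^{p-4}d^2,\qquad\big|\mathbb E[w(z')\operatorname{Re}\zeta]\big|\le Cr^{p-3}d.$$

For real $Z$ and $s$ this gives

$$\begin{aligned}
\mathbb E\big[w(z')(Z+sd\operatorname{Re}\zeta)^2\big]&\le w(z)Z^2+r^{p-4}d^2\big(-\gamma Z^2+C|Z||s|r+Cs^2r^2\big)\\
&\le w(z)Z^2+Cr^{p-2}s^2d^2.
\end{aligned}$$

Apply this conditionally with $z=F_{k-1}$, $Z=tY_{k-1}-b_0$ and $s=t\sigma_k$, and sum over $k$. ∎

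**Proof of Theorem 5.** Let $t>0$. In Lemma 9 take $q_k=(-i+t\sigma_k)d_k$. Then

$$X=b_J-b_0+tY_J,\qquad|q_k|^2=(1+t^2\sigma_k^2)d_k^2.$$

For harmonic $h$ one has the exact identities

$$\mathbb E[h(z+d\zeta)\operatorname{Re}\zeta]=\tfrac d2h_a(z),\qquad\mathbb E[h(z+d\zeta)\operatorname{Im}\zeta]=\tfrac d2h_b(z).$$

Apply them to $h=G_b$. Since $G_b(F_k)$ is a martingale, we obtain

$$\mathbb E[G_b(F_J)(b_J-b_0)]=\frac12\sum_{k\le J}\mathbb E[G_{bb}(F_{k-1})d_k^2],\tag{8}$$

$$\mathbb E[G_b(F_J)Y_J]=\frac12\sum_{k\le J}\mathbb E[G_{ab}(F_{k-1})\sigma_kd_k^2]=\frac12S_J.\tag{9}$$

The relation $bW=G_b$ gives, with all functions evaluated at $F_J$,

$$WX^2=G_b\,(b_J-b_0)+2t\,G_bY_J-b_0G_b+W\,(tY_J-b_0)^2.$$

Insert this in the definition of $Q$. By (8), the first term cancels the part of the sum in (7) that does not contain $t$. By (9), what remains is

$$Q=tS_J-b_0G_b(\omega)+\mathbb E\big[W(F_J)(tY_J-b_0)^2\big]-\frac{t^2}2\sum_{k\le J}\mathbb E\big[G_{bb}(F_{k-1})\sigma_k^2d_k^2\big].$$

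By (2) and Lemma 11,

$$Q\ge(t-Ct^2)S_J-C,$$

with $C$ independent of $t$ and $J$. Take $t=1/(2C)$. By Lemma 10, $Q>0$ for large $J$. This contradicts Lemma 9, and proves Theorems 5 and 1. ∎

## 6. The endpoint $p=1$

For any envelope $U$ as in Lemma 6, put $\widetilde U(a,s)=U(a,(\sqrt s,0))$ for $s\ge0$. Taking $f=r\cos x_2$ in (1) gives

$$\int_{\mathbb T}\widetilde U(a+r\cos x,\ s+r^2\sin^2x)\,dx\le\widetilde U(a,s).\tag{10}$$

**Proof of Theorem 2.** Let $A=A_p(n)$ and $V=|\mathbf b|^p-A^p|a|^p$. By Lemma 4, $U(0)=0$. Let $\beta$ be a standard Brownian motion.

Iterate (10) $N$ times with $r^2=2t/N$. By the central limit theorem and the law of large numbers, the total increment converges in law to $(\beta_t,t)$ as $N\to\infty$. Its first coordinate is bounded in $L^2$, so the $p$-th moments of that coordinate converge too. The function $\widetilde U+A^p|a|^p$ is nonnegative and lower semicontinuous. Hence the portmanteau theorem gives

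$$\mathbb E\,\widetilde U(a+\beta_t,s+t)\le\widetilde U(a,s).$$

So $\widetilde U(\beta_t,t)$ is a supermartingale that starts at $0$ and dominates $t^{p/2}-A^p|\beta_t|^p$. Therefore

$$\mathbb E\,\tau^{p/2}\le A^p\,\mathbb E|\beta_\tau|^p\tag{11}$$

for stopping times with finitely many values. By approximation, (11) holds for all bounded stopping times. This is the square function inequality studied by Davis [8].

Let $\tau_0$ be the hitting time of $-1$, and take $\tau=\min(\tau_0,T)$. By the reflection principle, $\mathbb P(\tau_0>t)\sim\sqrt{2/(\pi t)}$. Thus, as $T\to\infty$,

$$\mathbb E\,\tau^{p/2}\sim\frac p{p-1}\sqrt{\frac2\pi}\;T^{(p-1)/2}.$$

The reflection principle also gives

$$\mathbb E(1+\beta_\tau)^p=\mathbb E\big[(\beta_T+1)_+^p-(\beta_T-1)_+^p\big]\sim p\,\mathbb E|\beta_T|^{p-1}=\frac{p\,2^{(p-1)/2}\Gamma(p/2)}{\sqrt\pi}\,T^{(p-1)/2}.$$

This tends to infinity, so $\mathbb E|\beta_\tau|^p$ has the same asymptotics. Substitution in (11) proves the stated bound. The last assertion follows from $\Gamma(1/2)=\sqrt\pi$ and $c_p\sim2/(\pi(p-1))$ as $p\to1$. ∎

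**Proof of Theorem 3.** Suppose that $K(n)\le K_D$. Let

$$V=\mathbf 1_{\{|\mathbf b|>1\}}-K_D|a|.$$

Lemma 6 applies to $V$, and $U(0)=0$ by Lemma 4. So $U_0$ is superharmonic.

Let $h$ be the Poisson integral of the boundary values $|a|$ in the strip $|b|<1$. Then $h>|a|$ in the strip, and

$$h(0)=\int_{\mathbb R}\frac{|a|\,da}{2\cosh(\pi a/2)}=\frac1{K_D}.$$

For $\rho>1$, the function $U_0(z)-1+K_D\,\rho\,h(z/\rho)$ is superharmonic and at least $-1$ in the strip $|b|<\rho$. It is lower semicontinuous up to the boundary lines and nonnegative on them. By the Phragmén–Lindelöf principle it is nonnegative.

Letting $\rho\downarrow1$ gives $U_0\ge g:=1-K_Dh$ in $|b|<1$. Equality holds at $0$. By the strong minimum principle, $U_0=g$ throughout the strip.

Now expand (10) to second order in $r$, with $s=b^2$. This gives

$$g_{aa}+g_b/b\le0\qquad(0<b<1).\tag{12}$$

The positive harmonic function $h-a$ vanishes on the boundary near the point $(a,b)=(1,1)$. By reflection it extends harmonically across the boundary there. At that point $h_{aa}=0$, and Hopf's lemma gives $h_b<0$. Hence $g_{aa}+g_b/b>0$ near $(1,1)$, which contradicts (12). ∎
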